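# The density of states of the Anderson model and of random band matrices is analytic at every disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the density of states of the Anderson model with Gaussian potential is real analytic on the whole real line, in every dimension and at every positive disorder. The averaged Green function decays exponentially at every real energy. Analyticity also holds for Gaussian band matrices of any fixed width in any dimension. For bounded potentials, including the uniform distribution, we prove that the density of states in two dimensions is $C^\infty$ at every disorder.

## 1. Introduction

### 1.1 Previous results

Disertori and Lager prove that the density of states (DOS) of a two-dimensional Gaussian band matrix is smooth in infinite volume. They treat one variance profile, large width $W$, and part of the bulk. Band matrices serve as a proxy for the Anderson model at weak disorder. The underlying question goes back to Edwards and Thouless (1971):

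> Is the DOS analytic at all energies and all disorder strengths, in particular in the metallic phase and across the mobility edge?

The best previous results known to me, cited from memory, are these.

* **All dimensions and disorders.** The DOS is bounded (Wegner 1981). It is analytic for the exactly solvable Cauchy potential (Lloyd 1969), and hence for laws with a Cauchy convolution factor.
* **One dimension.** Smoothness and analyticity are due to Simon–Taylor (1985) and Campanino–Klein (1986).
* **Higher dimensions.** Regularity is known at large disorder or extreme energies (Constantinescu–Fröhlich–Spencer 1984, Bovier–Campanino–Klein–Perez 1988), in the localized regime (Dolai–Krishna–Mallick 2020), and on trees for nearly Cauchy laws (Acosta–Klein 1992).
* **Weak disorder, $d\ge2$.** Resolvent estimates (Poirot 1999, Black–Drogin–Hernández 2025) require $\operatorname{Im}z$ to exceed a power of the disorder. As far as I know, even continuity of the DOS was open here for Gaussian and uniform potentials.
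* **Band matrices.** Smoothness in the bulk is known for large $W$ and the profile $(-W^2\Delta+1)^{-1}$ in $d=3$ (Disertori–Pinson–Spencer), $d=2$ (Disertori–Lager) and $d=1$ (Disertori–Lohmann–Sodin, following M. and T. Shcherbina). Constantinescu–Felder–Gawędzki–Kupiainen treated an orbital model with dominant diagonal disorder. The 2025 delocalization theorems (Yau–Yin, Dubova–Yang–Yau–Yin, Erdős–Riabov) concern volumes polynomial in $W$.

### 1.2 New results

Call a probability density $\rho$ **admissible** if $\rho=f^2$, where $f>0$ on $\mathbb R$ and $f$ extends holomorphically to a strip $|\operatorname{Im}z|<a$ with $|f(z)|\le C(1+|z|)^{-2}$. Gaussian densities of every positive variance are admissible. So are logistic densities and Student densities with at least three degrees of freedom.

Let $\Lambda$ be a finite set and
$$H=T+\operatorname{diag}(V_x)_{x\in\Lambda},\qquad G(z)=(H-z)^{-1}.$$
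The $V_x$ are i.i.d. with admissible density $\rho$. The matrix $T$ is Hermitian and independent of $V$. Its entries are independent up to symmetry, and may be deterministic. We assume
$$\sigma_{xy}:=(\mathbb E|T_{xy}|^4)^{1/4},\qquad \max_x\sum_y\sigma_{xy}\le\tau. \tag{1}$$

**Theorem 1.** Fix $\rho$, $\tau\ge1$ and $E_0\ge1$. There is $\eta=\eta(\rho,\tau,E_0)\in(0,1]$, independent of $\Lambda$ and $T$, with the following properties. Put $\Omega=\{|\operatorname{Re}z|<E_0,\ \operatorname{Im}z>-\eta\}$.

**(a)** For $k\ge1$ and deterministic matrices $A_j$, the function
$$\mathbb E\,[G(z_1)A_1G(z_2)\cdots A_{k-1}G(z_k)]$$
continues holomorphically from $\operatorname{Im}z_j>0$ to $\Omega^k$, with operator norm at most $\eta^{-k}\prod\|A_j\|$. In particular, $\|\mathbb EG(z)\|\le1/\eta$ on $\Omega$.

**(b)** Suppose also that $\max_x\sum_y\sigma_{xy}e^{d(x,y)}\le\tau$ for a metric $d$ on $\Lambda$. On each compact subset of $\Omega$, the continuations satisfy
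$$|\mathbb EG_{xy}(z)|+|\mathbb E[G_{xy}(z)G_{yx}(z)]|\le Ce^{-c\,d(x,y)},$$
with $C,c>0$ independent of $\Lambda$ and $T$.

Write $T_0$ for the adjacency operator of a graph.

**Corollary 2.**

**(i) Anderson model.** Let $H=T_0+\lambda V$ on $\mathbb Z^d$, or on any connected graph of bounded degree, with Gaussian or other admissible $V$. For every $\lambda>0$, the averaged spectral measure at each site has a density that is real analytic on $\mathbb R$. The boundary values $\mathbb EG_{xy}(E+i0)$ exist and decay exponentially in the distance, locally uniformly in $E\in\mathbb R$.

**(ii) Band matrices.** Let $H$ be a real symmetric or Hermitian matrix with independent centered Gaussian entries of variances $J_{xy}$. Suppose $\inf J_{xx}>0$ and $\sup_x\sum_y\sqrt{J_{xy}}<\infty$, uniformly in the volume. Then the averaged DOS satisfies
$$|\partial_E^n\bar\rho_\Lambda(E)|\le n!\,\eta^{-n-1}\qquad(n\ge0,\ |E|\le E_0-1)$$
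uniformly in $\Lambda$, and every infinite-volume limit is real analytic on $\mathbb R$. This covers $J=(-W^2\Delta+1)^{-1}$ for every $d$ and every $W$.

For bounded potentials the DOS has compact support, so it cannot be analytic on $\mathbb R$. A different argument gives smoothness in the plane.

**Theorem 3.** Let $H=T_0+V$ on $\mathbb Z^2$, where the $V_x$ are i.i.d. with a compactly supported, lower semicontinuous density. An example is the uniform density on $(-\lambda,\lambda)$, for any $\lambda>0$. Then the DOS is $C^\infty$ on $\mathbb R$.

**What is not proved.** Our $\eta$ deteriorates as $\lambda\to0$ or $W\to\infty$, so we do not recover the semicircle asymptotics of Disertori and Lager. We do not determine the spectral type. Bounded potentials in $d\ge3$ are not covered.

### 1.3 Method and credits

The matrix $\mathbb EG(z)$ is a compression of the resolvent of one self-adjoint operator on $\mathbb C^\Lambda\otimes L^2(\mathbb P)$. Call a site $x$ *excited* in a state that has mean zero in $V_x$. We deform the operator twice without changing the compression. The first deformation adds damping when the particle's own site is excited. The second adds damping when a neighbouring site is excited. The eigenvalue equation forces such excitations to occur.

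A plain contour shift in the $V_x$ loses a constant factor per site. Our deformations lose nothing, so no small parameter is needed.

The enlarged space is Mookerjee's augmented space. Complex deformation is due to Aguilar–Combes and Hunziker, and positive commutators to Mourre. Finite-rank corrections to a conjugate operator appear in Bach–Fröhlich–Sigal–Soffer. The commutator count in Step 4 below is Robinson's argument for spin systems. Lemma 6 uses the principle of Dorronsoro and Jones that Lipschitz curves are nearly straight at most scales. The proofs rely only on textbook results.

## 2. Two one-variable lemmas

Write $\mathbf 1$ for the constant function, $I$ for the identity, and $\operatorname{Re}X=(X+X^*)/2$. On $L^2(\rho)$, let $V$ be multiplication by $v$, let $P$ be the projection onto $\mathbf 1$, and let $Q=I-P$.

**Lemma 4 (one site).** For every $K>0$ there are a bounded self-adjoint operator $C\ge KQ-\frac18$ and bounded operators
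$$N_\theta=-i\theta C+O(\theta^2)\qquad(\theta\downarrow0,\text{ in norm})$$
such that, for every finite family $z_j$ with $\operatorname{Im}z_j>\|N_\theta\|$,
$$\Big\langle\mathbf 1,\prod_j(V+N_\theta-z_j)^{-1}\mathbf 1\Big\rangle=\int\prod_j(v-z_j)^{-1}\rho(v)\,dv. \tag{2}$$

*Proof.* **A model for $V$.** Let $S(z)=\int\rho(v)(v-z)^{-1}dv$ for $\operatorname{Im}z>0$. Moving the contour to $\operatorname{Im}v=-a/2$ continues $S$ across $\mathbb R$. By dominated convergence on that contour,
$$zS(z)+1=\int\frac{v\rho(v)}{v-z}\,dv\to0\qquad(|z|\to\infty,\ \operatorname{Im}z\ge-a/4).$$
Also $\operatorname{Im}S=\pi\rho>0$ on $\mathbb R$. Hence $|S(z)|\ge c(1+|z|)^{-1}$ in some strip around $\mathbb R$. There the function
$$\xi(z)=f(z)\big(S(z)\overline{S(\bar z)}\big)^{-1/2}$$
is holomorphic, and it is positive on $\mathbb R$. In a smaller strip, $\xi,\xi',\xi''$ are all $O((1+|z|)^{-1})$.

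Let $m=\int v\rho\,dv$. The off-diagonal blocks of $V$ with respect to $P,Q$ have rank one, so $QVQ$ is self-adjoint on $\mathbf 1^\perp$. Since $\mathbf 1$ is cyclic for $V$, the vector $QV\mathbf 1$ is cyclic for $QVQ$. Let $\nu$ be its spectral measure. The Schur complement formula gives
$$1/S(z)=m-z-\int\frac{d\nu(v)}{v-z}.$$
As $1/S$ is continuous up to $\mathbb R$, Stieltjes inversion gives $d\nu=\xi^2dv$. We may therefore identify $L^2(\rho)$ with $\mathbb C\oplus L^2(\mathbb R,dv)$ so that $\mathbf 1=(1,0)$ and
$$V(c,h)=\Big(mc+\int\xi h,\ \ c\xi+vh\Big).$$

**The deformation.** For real $u\in C_c^\infty(\mathbb R)$ and small $\theta$, put
$$g=2K+u^2/\xi^2,\qquad\gamma(v)=v-i\theta g(v),\qquad\xi_\theta=\xi(\gamma)\sqrt{\gamma'}.$$
Define $N_\theta$ by
$$(V+N_\theta)(c,h)=\Big(mc+\int\xi_\theta h,\ \ c\xi_\theta+\gamma h\Big).$$
For $\operatorname{Im}z>0$, Cauchy's theorem gives $\int\xi_\theta^2(\gamma-z)^{-1}dv=\int\xi^2(v-z)^{-1}dv$. The Schur complement formula then proves (2) for one factor. Partial fractions and differentiation give the general case.

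Since $g$ and $g'$ are bounded, Taylor's formula gives $\xi_\theta=\xi-i\theta w+O(\theta^2)$ in $L^2$, where
$$w=g\xi'+\tfrac12g'\xi=2K\xi'+uu'/\xi.$$
So $N_\theta=-i\theta C+O(\theta^2)$, where $C(c,h)=(\int wh,\ cw+gh)$ is bounded and self-adjoint. By Cauchy–Schwarz,
$$\langle(c,h),C(c,h)\rangle\ge\frac12\int g|h|^2-2|c|^2\int\frac{w^2}g .$$
The first term is at least $K\|h\|^2$. Moreover,
$$\int\frac{w^2}g\le8K^2\int\frac{\xi'^2}g+2\int u'^2 .$$
Take $u(v)=n^{1/4}\chi(v/n)$ with real $\chi\in C_c^\infty$ and $\chi(0)=1$, and let $n\to\infty$. The last integral is $O(n^{-1/2})$. The preceding one tends to zero by dominated convergence, since $g\ge2K$ and $g\to\infty$ pointwise. Fix $n$ so large that $\int w^2/g\le1/16$. ∎

The next lemma handles unbounded entries of $T$.

**Lemma 5 (one bond).** Let $X$ be a complex random variable with $\|X\|_4=\sigma$, acting by multiplication on the $L^2$ space of its law. For $M\ge2$ there is an orthogonal projection $R$, preserving the domain of $X$, such that
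$$R\mathbf 1=0,\qquad\|(I-R)X\|\le2M\sigma,\qquad\|[R,X]\|\le6\sigma/M.$$
The same bounds hold for $\bar X$.

*Proof.* If $\sigma=0$, take $R=0$. Otherwise scale to $\sigma=1$. Let $h=1_{|X|>M}$, $p=\mathbb Eh\le M^{-4}$ and $b=(1-h)/\sqrt{1-p}$. Put
$$F=|b\rangle\langle b|-|\mathbf 1\rangle\langle\mathbf 1|,\qquad R=h+F.$$
Then $I-R$ projects onto the orthogonal sum of the constants and the mean-zero functions supported in $\{|X|\le M\}$. We have
$$\|b-\mathbf 1\|^2\le2p,\qquad \|X(b-\mathbf 1)\|^2\le M^{-2}+p^2\le2M^{-2}.$$
Hence $XF=|X(b-\mathbf 1)\rangle\langle b|+|X\mathbf 1\rangle\langle b-\mathbf 1|$ has norm at most $3/M$. The same holds for $\bar XF$, and so for $FX$ and $F\bar X$. Finally, $[R,X]=[F,X]$ and $(I-R)X=(1-h)X-FX$. ∎

## 3. Proof of Theorem 1

In Steps 1–6, all constants, including those in $O(\cdot)$, depend only on $\rho,\tau,E_0$.

### Step 1. Definitions

The space $\mathcal F=L^2(\mathbb P)$ is a tensor product. It has one factor for each site variable $V_x$, and one for each bond variable $T_e$, where $e=\{x,y\}$ and $x=y$ is allowed. For an operator $O$ on $L^2(\rho)$, write $O_x$ for its copy on the factor of $V_x$.

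On vectors $\psi=(\psi_x)\in\mathcal F^\Lambda$ define
$$(\mathbf H\psi)_x=V_x\psi_x+\sum_yT_{xy}\psi_y.$$
This is multiplication by a Hermitian random matrix, so it is self-adjoint. The vectors whose components lie in the domains of all $V_y$ and $T_e$ form a core $\mathcal D$. An operator on $\mathcal F$ acts on $\mathcal F^\Lambda$ componentwise.

Choose a bounded, compactly supported real function $\zeta$ with $\int\zeta\rho=0$ and $\int v\zeta\rho=1$. On $L^2(\rho)$ put
$$L=|\mathbf 1\rangle\langle\zeta|,\qquad Y=(L-L^*)/2i.$$
The operators $LV$, $VL$ and $PV$ are bounded, and
$$L=LQ,\qquad LV=P+LVQ. \tag{3}$$
Since $i[Y,V]=\operatorname{Re}[L,V]$, we obtain
$$i[Y,V]=I+\operatorname{Re}\big((LV-VL-I)Q\big),\qquad i[Q,V]=\operatorname{Re}(-2iPVQ). \tag{4}$$

Fix the constants
$$\ell=\|LV\|+E_0\|L\|,\qquad M=\max(2,96\tau\|Y\|),\qquad\beta=12\ell^2M^2\tau.$$
Let $R_e$ be given by Lemma 5 on the factor $e$, and define
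$$Z_x=I-\prod_{e\ni x}(I-R_e),\qquad D_x=Z_x+\beta\sum_{y\ne x}\sigma_{xy}Q_y,\qquad B=\sum_xD_xY_x.$$
(For deterministic $T$, all $Z_x$ vanish.) The $Z_x$ are commuting orthogonal projections. Each $D_x$ is self-adjoint, annihilates $\mathbf 1$, and commutes with all operators on the site factor $x$. Therefore
$$B=B^*,\qquad B\mathbf 1=0. \tag{5}$$

### Step 2. Approximate eigenvectors carry excitations

Put $K_0=1+3\ell^2+\beta\tau$. We claim that for $|E|\le E_0$ and $\psi\in D(\mathbf H)$,
$$\|\psi\|^2\le\sum_x\langle\psi_x,(D_x+K_0Q_x)\psi_x\rangle+3\ell^2\|(\mathbf H-E)\psi\|^2. \tag{6}$$

It suffices to take $\psi\in\mathcal D$. Let $\varphi=(\mathbf H-E)\psi$. Applying $L_x$ to $\varphi_x$ and using (3) gives
$$P_x\psi_x=L_x\varphi_x-(LV-EL)_xQ_x\psi_x-\sum_yT_{xy}L_xQ_x\psi_y.$$
Apply $I-Z_x$. Lemma 5 gives $\|(I-Z_x)T_{xy}\|\le2M\sigma_{xy}$. By Cauchy–Schwarz and (1),
$$\|(I-Z_x)P_x\psi_x\|^2\le3\ell^2\|\varphi_x\|^2+3\ell^2\|Q_x\psi_x\|^2+\beta\sum_y\sigma_{xy}\|Q_x\psi_y\|^2.$$
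Insert this into
$$\|\psi_x\|^2\le\|Q_x\psi_x\|^2+\|Z_x\psi_x\|^2+\|(I-Z_x)P_x\psi_x\|^2$$
and sum over $x$. In the double sum, exchange $x$ and $y$, and bound the diagonal terms using $\sigma_{xx}\le\tau$. This proves (6).

### Step 3. A positive commutator

Only $Z_x$ and $Z_y$ can fail to commute with $T_{xy}$. Thus
$$[B,T_{xy}]=\sum_{w\in\{x,y\}}[Z_w,T_{xy}]Y_w,\qquad\|[B,T_{xy}]\|\le12\|Y\|\sigma_{xy}/M. \tag{7}$$
By the Schur test, the matrix with these entries has norm at most $1/8$.

Next, by (4),
$$i[B,V_x]=D_x\,i[Y_x,V_x]+\beta\,i[Q_x,V_x]\sum_{y\ne x}\sigma_{xy}Y_y=D_x+\operatorname{Re}(X_xQ_x), \tag{8}$$
where $\|X_x\|\le b$ for a constant $b$. Here we used that $D_x$ and $\sum_{y\ne x}\sigma_{xy}Y_y$ are self-adjoint, uniformly bounded, and commute with operators on the site factor $x$. By Cauchy–Schwarz,
$$\operatorname{Re}(X_xQ_x)\ge-\tfrac18-2b^2Q_x.$$

Now apply Lemma 4 with $K=K_0+2b^2$. No earlier constant depends on this choice. Define
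$$\Gamma=\operatorname{diag}(C_x)+i[B,\mathbf H].$$
This operator is self-adjoint, has norm $O(1)$, and satisfies $\Gamma\ge\operatorname{diag}(D_x+K_0Q_x)-\frac38$. With (6) we get
$$\langle\psi,\Gamma\psi\rangle\ge\tfrac58\|\psi\|^2-3\ell^2\|(\mathbf H-E)\psi\|^2\qquad(|E|\le E_0). \tag{9}$$

### Step 4. The deformed operator

Since $\Lambda$ is finite, $B$ is bounded. It preserves $\mathcal D$ and has a bounded commutator with $\mathbf H$, so it is bounded on $D(\mathbf H)$ in the graph norm. With $\mathbf N_\theta=\operatorname{diag}(N_{\theta,x})$, we can therefore define
$$\mathbf H_\theta=e^{\theta B}(\mathbf H+\mathbf N_\theta)e^{-\theta B}\quad\text{on }D(\mathbf H).$$
Although $\|B\|$ grows with $\Lambda$, we claim that
$$\mathbf H_\theta=\mathbf H-i\theta\Gamma+O(\theta^2)\quad\text{in norm, uniformly in }\Lambda. \tag{10}$$

For $S\subset\Lambda$, let $\mathcal A_S$ be the algebra generated by:

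* the bounded operators on the site factors $x\in S$;
* the bounded operators on the bond factors $e\subset S$;
* the projections $R_e$, for all bonds $e$.

The operator $B$ is a sum of terms $Z_xY_x$, with label $\{x\}$, and $\beta\sigma_{xy}Q_yY_x$, with label $\{x,y\}$. Each term belongs to the algebra of its label. It commutes with $\mathcal A_S$ if its label is disjoint from $S$. The terms whose label contains a given site have total norm at most $\kappa=\|Y\|(1+2\beta\tau)$.

So if $O\in\mathcal A_S$, then $[B,O]$ is a sum of elements of algebras $\mathcal A_{S'}$ with $|S'|\le|S|+1$, of total norm at most $2\kappa|S|\|O\|$. For $|S|\le2$, iteration gives $\|\operatorname{ad}_B^nO\|\le(2\kappa)^n(n+1)!\|O\|$. Summing the exponential series,
$$\|e^{sB}Oe^{-sB}-O\|\le12\kappa s\|O\|\qquad(0\le s\le1/(4\kappa)). \tag{11}$$

Now write
$$\mathbf H_\theta=\mathbf H+\int_0^\theta e^{sB}[B,\mathbf H]e^{-sB}ds+e^{\theta B}\mathbf N_\theta e^{-\theta B}.$$
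By (7) and the first equality in (8), the $(x,y)$ entry of $[B,\mathbf H]$ is a sum of elements of algebras $\mathcal A_S$ with $|S|\le2$, of total norm $O(\sigma_{xy}+\delta_{xy})$. By (11) and the Schur test, the integral equals $\theta[B,\mathbf H]+O(\theta^2)$. By (11) and Lemma 4, the last term equals $-i\theta\operatorname{diag}(C_x)+O(\theta^2)$. This proves (10).

### Step 5. The averages are unchanged

Let $\iota:\mathbb C^\Lambda\to\mathcal F^\Lambda$ be the isometry $u\mapsto(u_x\mathbf 1)_x$. For $\operatorname{Im}z_j>\|N_\theta\|$ we claim
$$\mathbb E[G(z_1)A_1\cdots G(z_k)]=\iota^*(\mathbf H_\theta-z_1)^{-1}A_1\cdots(\mathbf H_\theta-z_k)^{-1}\iota. \tag{12}$$

By (5), $e^{-\theta B}\iota=\iota$ and $\iota^*e^{\theta B}=\iota^*$. Also $B$ commutes with the $A_j$. So we may replace $\mathbf H_\theta$ by $\mathbf H+\mathbf N_\theta$.

That operator is a direct integral over the values of $T$, so we may fix $T$. Both sides of (12) are then holomorphic in the stated region, and it suffices to take all $\operatorname{Im}z_j$ large.

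Expand each resolvent in its convergent Neumann series in $T$. Each term is a product of entries of $T$ and the $A_j$, times a product of one-site resolvents $(V_x+N_{\theta,x}-z_j)^{-1}$. Its expectation in $\mathbf 1$ factorizes over sites. By (2), it is unchanged when $N_\theta$ is replaced by $0$. This proves (12).

### Step 6. The resolvent bound

Let $z=E+iy$ with $|E|\le E_0$ and $y\ge-\theta/8$. Suppose a unit vector $\psi$ satisfies $\|(\mathbf H_\theta-z)\psi\|\le\theta/8$. Taking the imaginary part of $\langle\psi,(\mathbf H_\theta-z)\psi\rangle$ and using (10),
$$|\theta\langle\psi,\Gamma\psi\rangle+y|\le\theta/8+O(\theta^2).$$
Hence $\langle\psi,\Gamma\psi\rangle\le\frac14+O(\theta)$ and $|y|=O(\theta)$. Using (10) again, $\|(\mathbf H-E)\psi\|=O(\theta)$. Then (9) gives $\langle\psi,\Gamma\psi\rangle\ge\frac58-O(\theta^2)$.

This is a contradiction for small $\theta=\theta(\rho,\tau,E_0)$. Fix such a $\theta\le1$ and set $\eta=\theta/8$. We have shown
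$$\|(\mathbf H_\theta-z)\psi\|\ge\eta\|\psi\|\qquad(z\in\Omega).$$
The resolvent set of $\mathbf H_\theta$ contains all $z$ with large imaginary part. Its intersection with $\Omega$ is open, and it is relatively closed by this uniform bound. So it contains $\Omega$, and $\|(\mathbf H_\theta-z)^{-1}\|\le1/\eta$ there. The right side of (12) is the required continuation. This proves (a).

### Step 7. Exponential decay

For $x\ne y$ we have $G_{xy}=-G_{xx}\sum_{w\ne x}T_{xw}G^{(x)}_{wy}$, where $G^{(x)}$ is the resolvent with site $x$ removed. Iterating expresses $G_{xy}$ as a sum over self-avoiding paths. Each diagonal resolvent entry is bounded by $1/\operatorname{Im}z$, and the bonds of such a path are independent. Thus, for $\operatorname{Im}z\ge\tau+1$,
$$\mathbb E|G_{xy}G_{yx}|\le\mathbb E|G_{xy}|\le e^{-d(x,y)}\sum_{n\ge0}\frac{\tau^n}{(\operatorname{Im}z)^{n+1}}\le e^{-d(x,y)}.$$

By (a), both functions in (b) are holomorphic and bounded by $\eta^{-2}$ on $\Omega$; for the second, take $A_1=|\delta_y\rangle\langle\delta_y|$. They are bounded by $e^{-d(x,y)}$ on a fixed closed disc in $\Omega$. The two-constants theorem bounds them by $\eta^{-2}e^{-\omega(z)d(x,y)}$, where $\omega$ is the harmonic measure of that disc. As $\omega$ has a positive lower bound on compact subsets of $\Omega$, (b) follows. ∎

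## 4. Proof of Corollary 2

(i) The density of $\lambda V_x$ is admissible. The hypothesis of Theorem 1(b) holds for the graph distance, with $\tau$ depending only on the maximal degree.

Finitely supported vectors form a core for $H$, so the finite-volume restrictions converge to $H$ in the strong resolvent sense. Hence the averaged resolvent entries converge for $\operatorname{Im}z>0$. By Vitali's theorem their continuations converge on $\Omega$, and the bounds persist. By Stieltjes inversion, the averaged spectral measure has density $\pi^{-1}\operatorname{Im}\mathbb EG_{xx}(E+i0)$ on $(-E_0,E_0)$. This is real analytic, and $E_0$ is arbitrary.

(ii) Write $H_{xx}=V_x+T_{xx}$ in law, with independent centered Gaussians and $\operatorname{Var}V_x=\inf J_{xx}$. Then $\sigma_{xy}\le3^{1/4}\sqrt{J_{xy}}$, so (1) holds. Apply Cauchy's estimates to $|\Lambda|^{-1}\operatorname{Tr}\mathbb EG(z)$, and use Montel's theorem to pass to limits. The profile $(-W^2\Delta+1)^{-1}$ decays exponentially and has diagonal at least $(2dW^2+1)^{-1}$, uniformly in the volume. ∎

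## 5. Proof of Theorem 3

This section is independent of the preceding ones and uses its own notation. Dimension two enters through the next lemma and the variance bound in Step 4.

**Lemma 6.** There is an absolute constant $C_0$ such that for every $\varepsilon>0$ there is an integer $q\ge2$ with the following property. For each integer $k\ge1$ there are families $\mathcal U_s$, for $s\in\{kq,kq^2,\dots,kq^{q^2}\}$, such that:

1. each $U\in\mathcal U_s$ is a union of at most $C_0s$ closed squares of the grid of mesh $1/s$;
2. $|\mathcal U_s|\le e^{\varepsilon s}$;
3. every 1-Lipschitz curve $\gamma:[0,1]\to\mathbb R^2$ with $\gamma(0)=0$ lies in a member of some $\mathcal U_s$.

*Proof.* Let $\gamma_j$ be the linear interpolation of $\gamma$ on $kq^j$ equal intervals. The differences $\gamma_{j+1}'-\gamma_j'$ are orthogonal in $L^2$, with total squared norm at most $1$. So $\|\gamma_{j+1}'-\gamma_j'\|_1\le1/q$ for some $0\le j<q^2$.

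Put $m=kq^j$ and $s=qm$. For each of the $m$ intervals $I_i$ of $\gamma_j$, let
$$b_i=2+\Big\lceil s\int_{I_i}|\gamma_{j+1}'-\gamma_j'|\Big\rceil.$$
Then $2\le b_i\le2q+2$ and $\sum b_i\le4m$.

Round the vertices of $\gamma_j$ to $s^{-1}\mathbb Z^2$. The resulting polygon starts at $0$ and has segments of length at most $(q+2)/s$. Since $|\gamma-\gamma_{j+1}|\le1/s$, the arc $\gamma(I_i)$ lies within distance $b_i/s$ of the $i$-th segment. These neighbourhoods meet at most $C\sum qb_i\le C_0s$ grid squares.

Let $\mathcal U_s$ consist of the unions obtained from all polygons and integers $b_i$ satisfying these constraints. There are at most $(2q+5)^{2m}2^{4m}$ of them. As $m=s/q$, this is at most $e^{\varepsilon s}$ for large $q$. ∎

Let $\rho$ be the single-site density, supported in $[-\lambda,\lambda]$, and set
$$F(V)=\langle\delta_0,e^{-it(T_0+V)}\delta_0\rangle.$$
Since $\mathbb EF$ is the Fourier transform of the DOS measure, it suffices to prove $\mathbb EF=O(t^{-N})$ as $t\to+\infty$, for each fixed $N$.

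### Step 1. Short paths

Let $n=\lceil12t\rceil$ and $\Lambda=[-n,n]^2\cap\mathbb Z^2$. Let $F_1$ be the Dyson series of $F$ in powers of $T_0$, truncated at order $n$. For every bounded real $V$,
$$|F-F_1|\le\sum_{j>n}(4t)^j/j!\le e^{-t},\qquad F_1(V)=\int e^{-i\langle\ell,V\rangle}\,d\mu(\ell). \tag{13}$$
Here $\mu$ is a finite complex measure on occupation-time vectors $\ell\ge0$. Each $\ell$ is supported on a path from $0$ with at most $n$ steps. In particular $F_1$ depends only on $V|_\Lambda$, and we set $V=0$ outside $\Lambda$.

### Step 2. Bad sites and weights

Put $A=4+(2\lambda+6)^2$, $r=10(N+2)$ and $\delta=(8A)^{-r}$. By lower semicontinuity we can write
$$\rho=(1-\delta)f^2+\delta\rho_1,$$
where $f\in C_c^\infty$ is real, $\int f^2=1$, and $\rho_1$ is a probability density. Accordingly, declare each site of $\Lambda$ *bad* independently with probability $\delta$. Draw $V_x$ from $\rho_1$ at bad sites and from $f^2$ at the other sites of $\Lambda$. Let $\mathcal B$ be the bad set.

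Let $\mathcal S=\{e_1,2e_1,e_1+e_2,e_1-e_2\}$. Define on $\mathbb Z^2$
$$a_y=1+A\sum_{e\in\mathcal S}1_{\mathcal B}(y-e)\,a_{y-e},\qquad w=a\,1_{\mathcal B^c}.$$
The recursion terminates, because $\mathcal B$ is finite and each step increases the first coordinate.

Let $|E|\le\lambda+6$ and $\varphi=(H-E)\psi$. The equation at $x+e_1$ and Cauchy–Schwarz give
$$|\psi(x)|^2\le A\Big(|\varphi(x+e_1)|^2+\sum_{e\in\mathcal S}|\psi(x+e)|^2\Big).$$
Multiply by $a_x$ and sum over $x\in\mathcal B$. The $\psi$-terms on the right become $\sum_y(a_y-1)|\psi(y)|^2$. Rearranging,
$$\|\psi\|^2\le\langle\psi,w\psi\rangle+A\|a\|_\infty\|(H-E)\psi\|^2. \tag{14}$$

Apply Lemma 6 with $k=\lceil n^{1/10}\rceil$ and an $\varepsilon$ that will be chosen in Step 4, depending only on $f$. Every scale satisfies $s\asymp n^{1/10}$. A *cell* is the set of lattice points in a square that meets $\Lambda$ and belongs to one of the grids of mesh $n/s$. We claim that, with probability $1-O(n^{-N})$,
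$$\|a\|_\infty\le n^{1/10},\qquad\sum_{x\in\mathcal C}a_x^2\le5|\mathcal C|\quad\text{for every cell }\mathcal C. \tag{15}$$

Expanding the recursion over directed paths of bad sites gives
$$\|a_x\|_{L^r}\le\sum_{j\ge0}(4A\delta^{1/r})^j=2.$$
Markov's inequality at the $O(n^2)$ sites where $a_x$ can exceed $1$ proves the first bound.

A directed path of $k$ bad sites exists with probability $O(n^2(4\delta)^k)$. Let $\tilde a_x$ be the path sum restricted to lengths below $k$, capped at $n^{1/10}$. Outside the two exceptional events, $a=\tilde a$. We have $\mathbb E\tilde a_x^2\le4$, and changing one site changes $\sum_{\mathcal C}\tilde a_x^2$ by $O(n^{2/5})$. This sum depends on $O(|\mathcal C|)$ sites, and $|\mathcal C|\asymp n^{9/5}$. By McDiarmid's inequality it exceeds $5|\mathcal C|$ with probability at most $e^{-cn}$. A union bound proves (15).

From now on, condition on a set $\mathcal B$ satisfying (15), and on $V|_{\mathcal B}$.

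### Step 3. Low frequencies in the direction $w$ are negligible

Let $\omega\in\mathbb C$ satisfy $|\omega|\le t^{-1/2}$ and $\operatorname{Im}\omega=-\theta\le0$. We claim
$$|F(V+\omega w)|\le Ct\,e^{-\theta t/4}. \tag{16}$$
The evolution is a contraction, so we may assume $\theta\ge1/t$. Note that $\|\omega w\|_\infty=O(t^{-2/5})$.

Let $z=E+iy$ with $|E|\le\lambda+6$ and $y\ge-\theta/4$. Suppose a unit vector satisfies $\|(H+\omega w-z)\psi\|\le\theta/4$. Taking imaginary parts gives $\langle\psi,w\psi\rangle\le\frac12$ and $|y|\le\theta/4$. Then $\|(H-E)\psi\|=O(t^{-2/5})$, which contradicts (14) for large $t$. As in Section 3, Step 6, the resolvent therefore exists at these $z$ and has norm at most $4/\theta$.

The spectrum of $H+\omega w$ lies within $o(1)$ of $[-\lambda-4,\lambda+4]$. So it is enclosed by the rectangle $|\operatorname{Re}z|\le\lambda+6$, $-1\le\operatorname{Im}z\le-\theta/4$. Cauchy's formula for $e^{-itz}$ on this rectangle proves (16).

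Choose $\chi\in C_c^\infty(-\frac18,\frac18)$ equal to $1$ on $[-\frac1{16},\frac1{16}]$, and write $\chi(y)=\int\kappa(u)e^{-iuy}du$. By Paley–Wiener, $\kappa$ is entire and $|\kappa(u)|\le C_j(1+|u|)^{-j}e^{|\operatorname{Im}u|/8}$ for every $j$. Define
$$F_2(V)=\int_{\mathbb R}\kappa(u)F_1(V+uw/t)\,du.$$
Replace $F_1$ by $F$, at a cost $O(e^{-t})$. Then deform the segment $[-\sqrt t,\sqrt t]$ into the lower semicircle. On the new contour $|u|\ge\sqrt t$. Using (16) on the semicircle and $|F|\le1$ on the real axis, we obtain
$$F_2(V)=O(t^{-N})\qquad\text{whenever }\|V\|_\infty\le\lambda. \tag{17}$$

### Step 4. High frequencies average out

By (13), the function
$$F_3(V)=F_1(V)-F_2(V)=\int\big(1-\chi(\langle\ell,w\rangle/t)\big)e^{-i\langle\ell,V\rangle}d\mu(\ell)$$
is bounded by an absolute constant for all real $V$. It involves only vectors $\ell$ with $\langle\ell,w\rangle\ge t/16$.

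The variables at the good sites $\mathcal G=\Lambda\setminus\mathcal B$ have density $\Psi^2$, where $\Psi=\prod_{x\in\mathcal G}f(V_x)$. Let $\hat\Psi$ be its unitary Fourier transform. Under the probability density $|\hat\Psi(p)|^2$, the $p_x$ are i.i.d., symmetric, and have all moments. Define
$$\mathcal T=\Big\{p:\ \Big|\sum_{x\in nU\cap\mathcal G}w_xp_x\Big|<\frac t{32}\ \text{ for all }s\text{ and all }U\in\mathcal U_s\Big\}.$$

With probability $1-O(n^{-2N})$, all $|p_x|\le n^{1/10}$. Replace $p_x$ by $p_x1_{|p_x|\le n^{1/10}}$, which still has mean zero. For $U\in\mathcal U_s$, (15) gives
$$\sum_{x\in nU\cap\mathcal G}w_x^2\le20C_0n^2/s,$$
and each summand $w_xp_x$ is now bounded by $n^{1/5}$. By Bernstein's inequality, the condition for $U$ fails with probability at most $2e^{-cs}$ for large $t$, where $c>0$ depends only on $f$. Choose $\varepsilon=c/2$. A union bound then gives
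$$\int_{\mathcal T^c}|\hat\Psi|^2=O(t^{-2N}).$$

Define $\Psi_1$ by $\hat\Psi_1=1_{\mathcal T}\hat\Psi$. By Plancherel and Cauchy–Schwarz, $\|\Psi^2-|\Psi_1|^2\|_1=O(t^{-N})$.

The Fourier transform of $|\Psi_1|^2$ vanishes at $\ell|_{\mathcal G}$ unless $\ell|_{\mathcal G}=p-p'$ for some $p,p'\in\mathcal T$. By Lemma 6, the support of $\ell$ lies in some $nU$. Such a representation would therefore give
$$\langle\ell,w\rangle=\sum_{x\in nU\cap\mathcal G}w_x(p_x-p'_x)<t/16.$$
No such $\ell$ occurs in $F_3$, so $\int F_3|\Psi_1|^2=0$. Since $F_3$ is bounded, $\int F_3\Psi^2=O(t^{-N})$.

Combining this with (13), (17) and the probability estimate for (15) gives $\mathbb EF=O(t^{-N})$. As $N$ is arbitrary, the DOS is $C^\infty$. ∎
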